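\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbf R}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\lambda}
\newcommand{\tP}{\tilde P}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\bx}{$\Box$\medskip}
\newcommand{\hd}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Explicit spacetime bounds for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We prove that a solution of mass at most $M$, $M\ge2$, to the defocusing, mass critical nonlinear Schr\"odinger equation in dimension $d\ge3$ has scattering size at most $\exp(M^{C(d)})$. For radial data we prove the bound $M^{C(d)}$, and we show that polynomial growth does occur. The main tools are a long-time Strichartz estimate and an interaction Morawetz estimate that hold for every solution, with constants polynomial in the mass.

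\section{Introduction}
Let $d\ge3$ and consider
\begin{equation}\label{nls}
iu_t+\Delta u=F(u)=|u|^{4/d}u,\qquad u(0)=u_0\in L^2(\R^d).
\end{equation}
Put $p=2+\frac4d$. The flow conserves the mass $\int|u|^2dx$ and the energy $E(u)=\int\frac12|\nabla u|^2+\frac1p|u|^p\,dx$. The scaling $u\mapsto\la^{d/2}u(\la^2t,\la x)$ and the Galilean transformations preserve the equation and the mass.

\begin{definition}
The scattering size of $u$ on an interval $I$ is $S(I)=\int_I\int|u|^p\,dx\,dt$. Let $\mathcal S(M)$ be the supremum of $S(I)$ over all solutions of mass at most $M$, and let $\mathcal S_{rad}(M)$ be the supremum over radial solutions.
\end{definition}

\begin{theorem}\label{local}
The problem (\ref{nls}) is locally well-posed in $C_tL^2_x\cap L^p_{t,x}$. A maximal solution with finite scattering size is global and scatters. If $u_0\in H^1$, the solution is global and lies in $C_tH^1_x$.
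\end{theorem}
\pf See \cite{C}. \bx

\begin{theorem}\label{dodson}
$\mathcal S(M)<\infty$ for every $M$.
\end{theorem}
\pf See Dodson \cite{D1}, and \cite{TVZ2}, \cite{KVZ} for radial data. \bx

Dimensions one and two are treated in \cite{D2}. These proofs exclude a minimal mass blowup solution, which is obtained by compactness \cite{TVZ1}, and so they give no rate. Wang \cite{W} recently found a direct proof of scattering when $d=2$. The behavior of $\mathcal S(M)$ for small $M$ is described in \cite{DMR}. Exponential bounds are known for the radial energy critical problem \cite{T2} and for the energy critical wave equation \cite{T3}. Polynomial bounds are known for some intercritical problems with radial Besov data \cite{D3}. To our knowledge, no explicit bound on $\mathcal S(M)$ or $\mathcal S_{rad}(M)$ was known for large $M$. We prove the following.

\begin{theorem}\label{main}
For $d\ge3$ there is $C=C(d)$ such that $\mathcal S(M)\le\exp(M^C)$ for all $M\ge2$.
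\end{theorem}

\begin{theorem}\label{radial}
For $d\ge3$ there is $C=C(d)$ such that $C^{-1}M^{1+1/d}\le\mathcal S_{rad}(M)\le M^C$ for all $M\ge2$.
\end{theorem}

\noindent\textbf{Remark:} One would like a polynomial bound for all data. We neither prove nor disprove this. Every estimate below has polynomial constants, and the exponential arises only when we count scales in the proof of theorem \ref{main}. We do not use theorem \ref{dodson}.

\hd{Outline of the Proof.} By theorem \ref{local} and approximation, it is enough to bound $S(I)$ for $H^1$ data and compact $I$. We follow the plan of \cite{D1}: a long-time Strichartz estimate, an interaction Morawetz estimate \cite{CKSTT1} localized in frequency as in \cite{CKSTT2}, and conservation of energy. A general solution has no single frequency scale or frequency center, so both must be replaced. For the scale we take
\[
N(t)=\|u(t)\|_{L^p}^{p/2},\qquad S(I)=\int_IN(t)^2dt,\qquad S_{>\la}(I)=\int_{I\cap\{N(t)>\la\}}N(t)^2dt,
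\]
and we define $S_{\ge\la}$ similarly. For the center we take a function $\xi(t,x)$, chosen at each point by a broad-narrow selection in the spirit of \cite{BG}.

The long-time estimate says that $u$ is locally close to a plane wave of frequency $\xi(t,x)$. Its proof uses the fact that two pieces of $u$ with different velocities pass through each other only once. (Monotonicity of this kind also underlies \cite{PV}.) As a result, spacetime splits into polynomially many boxes, in each of which one of the two pieces has small mass. This controls the errors in the Morawetz estimate and gives:

\begin{theorem}\label{mor}
For every solution of mass at most $M$, $M\ge2$, and every $\la>0$,
\[
K_\la(I):=\int_IN(t)^2\min\Big(1,\frac{N(t)}\la\Big)dt\le M^{C}\big(1+S_{>\la}(I)\big).
\]
\end{theorem}

Thus a huge $S(I)$ forces a long sequence of nested intervals on which $N(t)$ has smaller and smaller size. By an energy argument, based on a variant of the high-low method \cite{B1}, each of these scales must be visible in $|\hat u(t_*)|^2$ at one fixed time $t_*$. There is room for only $M^C$ of them. Nested intervals, and the removal of free waves in the radial case, are ideas from \cite{B2} and \cite{T2}.

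\hd{Outline of the Paper:} \S2 contains linear estimates and \S3 the long-time estimate. Theorem \ref{mor} is proved in \S4, theorem \ref{main} in \S5, and theorem \ref{radial} in \S6.

\section{The linear Schr\"odinger equation}
Constants $c,C>0$, and those implicit in $\lesssim$, depend only on $d$. We fix $M\ge2$ and write
\[
A\prec B\quad\text{if}\quad A\le M^CB .
\]
Let $D=-i\nabla$ and $\omega_\la(x)=\la^d\jb{\la x}^{-100d}$. A \emph{bump at scale $\la$} is a multiplier $m(D)$ with $m$ supported in a cube of side $O(\la)$ and $\partial^\alpha m=O_\alpha(\la^{-|\alpha|})$. Its kernel is $O(\omega_\la)$. The radial bump $P_{\le\la}$ has symbol $1$ on $|\xi|\le\la$ and $0$ on $|\xi|\ge2\la$. Put $P_{>\la}=1-P_{\le\la}$ and $P_\la=P_{\le2\la}-P_{\le\la}$.

\hd{Linear Strichartz Estimates:} Let $q=\frac{2d}{d-2}$, $X=L^\infty_tL^2_x\cap L^2_tL^q_x\subset L^p_{t,x}$, and $Y=L^2_tL^{q'}_x$. Let $\mathcal RG$ solve $(i\partial_t+\Delta)z=G$ with $z(t_0)=0$. By H\"older's inequality,
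\begin{equation}\label{hol}
\||f|^{4/d}g\|_{q'}^2\le\|f\|_2^{4/d}\int|f|^{4/d}|g|^2dx\le\|f\|_2^{8/d}\|g\|_q^2 .
\end{equation}
We use a variant of the $V^2$ norm of \cite{KoT}.

\begin{definition}
For $z$ with values in $L^2$ or $\ell^2L^2$, let $\|z\|_\V$ be the infimum of those $A$ for which $\sup_t\|z(t)\|\le A$ and
$\|e^{-it\Delta}z(t)-e^{-it'\Delta}z(t')\|^2\le\mathfrak m([t',t])$ for all $t'<t$, for some atomless measure $\mathfrak m$ of mass at most $A^2$.
\end{definition}
The endpoint Strichartz estimates \cite{KT} give
\begin{equation}\label{str}
\|z\|_X+\|z\|_\V\lesssim\|z(t_0)\|_2+\|(i\partial_t+\Delta)z\|_{Y+L^1_tL^2_x}.
\end{equation}

\begin{lemma}\label{transfer}
Let $W_k\ge0$, and let $Z_k$ be closed subspaces of $L^2$ invariant under $e^{it\Delta}$. Suppose that for $\phi\in Z_k$,
\[
\iint W_k|e^{it\Delta}\phi|^2\le\delta\|\phi\|_2^2,\qquad\int W_k(t)|\phi|^2dx\le b(t)\|\phi\|_2^2,\qquad\int b\,dt\le B .
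\]
If $z_k(t)\in Z_k$, then $\sum_k\iint W_k|z_k|^2\lesssim\delta\log^2(2+B/\delta)\|(z_k)\|_\V^2$.
\end{lemma}
\pf Let $A$, $\mathfrak m$ be as in the definition. Bisect the time interval repeatedly into $2^j$ intervals of equal $\mathfrak m$-measure. On each of them let $z^j$ be the free solution that equals $z$ at the left endpoint. Then $z^j-z^{j-1}$ consists of $2^j$ free solutions of squared norm at most $2^{-j}A^2$. So it has weighted $L^2$ norm at most $\delta^{1/2}A$, and so does $z^0$. The weighted norm of $z-z^n$ is at most $(2^{-n}B)^{1/2}A$. Take $2^n\sim2+B/\delta$. \bx

The next lemma is a form of the endpoint smoothing estimate of \cite{IK}.

\begin{lemma}\label{lateral}
Let $J$ be a compact interval with left endpoint $t_0$, and let $w(t)=w_0+\mathrm{dist}(t,\partial J)$, $w_0>0$. Let $P$ be a bump at scale $1$ supported in $\{\xi_1\ge2,\ |\xi|\lesssim1\}$. If $G$ is supported in $\{t\in J,\ |x_1-b|\le2w(t)\}$, then
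$\|\mathcal RPG\|_X+\|\mathcal RPG\|_\V\lesssim\|w^{1/2}G\|_{L^2_{t,x}}$.
\end{lemma}
\pf First take $G=\delta(x_1)G_0(t,x')$, with $P$ supported in $\xi_1\ge1$. Let $\mathcal K(t,x)$ be the kernel of $e^{it\Delta}P$. By Plancherel and the change of variable $\xi_1\mapsto|\xi|^2$, the function $\mathcal K*G$ is a free solution of norm $O(\|G_0\|_2)$. Applied to restrictions of $G_0$ in time, this gives the $\V$ bound. By nonstationary phase, $(1_{t>0}-1_{x_1>0})\mathcal K$ decays rapidly in $(t,x)$. So $i\mathcal RPG-1_{x_1>0}(\mathcal K*G)$ is bounded in $X$ by Young's inequality, which gives the $X$ bound.

In general, on each half of $J$ write $G$ as an integral over $|\sigma|\le2$ of sources on the planes $x_1=b+\sigma w(t)$, with densities $wG$. These planes have speed at most $2$. Apply a Galilean transformation to each of them, and then Cauchy--Schwarz in $\sigma$. \bx

\hd{Bilinear Estimates:}
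\begin{theorem}\label{tao}
Let $r>\frac{d+3}{d+1}$. If $\hat\phi_1,\hat\phi_2$ are supported in cubes of side $\ell$ at distance $\sim\ell$, then
$\|e^{it\Delta}\phi_1\,e^{it\Delta}\phi_2\|_{L^r_{t,x}}\lesssim_r\ell^{d-(d+2)/r}\|\phi_1\|_2\|\phi_2\|_2$.
\end{theorem}
\pf See \cite{T1}. \bx

\begin{lemma}\label{gain}
There is $\theta=\theta(d)\in(0,\frac14]$ with the following property. Let $0<\nu\le1$, let $\mathcal T\subset\R$ have measure $O(\nu^{-4})$, and let $Q$ be a cube of side $O(1)$. Suppose $g\ge0$ satisfies $\|g(t)\|_2\prec1$ and $\|g(t)\|_p^p\lesssim\nu^2$ on $\mathcal T$, and
\begin{equation}\label{strip}
\int_{J\cap\mathcal T}\int_{|x_1-2\xi_1t-b|\le|J|^{1/2}}g^2\,dx\,dt\prec|J|^{1/2}
\end{equation}
for all intervals $J$ with $|J|\ge1$, all $b\in\R$, and all $\xi$ with $\mathrm{dist}(\xi,Q)\le1$. If $z$ has Fourier support in $Q$, then
\[
\int_{\mathcal T}\int g^{4/d}|z|^2\prec\nu^\theta\|z\|_\V^2 .
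\]
The same bound holds for the sum over a family $(g_k,Q_k,z_k)$ that satisfies the hypotheses uniformly.
\end{lemma}
\pf By lemma \ref{transfer} and Bernstein's inequality, it suffices to treat $z=e^{it\Delta}P\phi$ with $\|\phi\|_2=1$. Here $P$ is a bump equal to $1$ on $Q$ and supported within $\frac12$ of $Q$. On $\{g^{4/d}\ge\nu\}$ the mass of $g$ is $O(\nu)$, so this set contributes $O(\nu^{2/d})$ by (\ref{hol}). It remains to prove $\iint W|z|^2\prec\mu^c$ for dyadic $\mu\le1$, where
\[
W=\mu^21_{\{t\in\mathcal T,\ g^{4/d}\sim\mu^2\}} .
\]
At each time the support of $W$ has measure $\prec\mu^{-d}$. Fix $\frac{d+3}{d+1}<r<\frac{d+2}d$, and put
\[
a=\tfrac{d+2}r-d\in(0,1),\qquad\tau'=\tfrac1{10d},\qquad\tau=\tfrac{a\tau'}2,\qquad T=\mu^{-2-\tau},\qquad\ell_0\sim\mu^{1-\tau'}.
\]
Cut time into intervals of length $T$ and use a $TT^*$ argument. By the dispersive estimate and Schur's test, nonadjacent intervals contribute $\prec\mu^{2-d}T^{1-d/2}=\mu^{\tau(d/2-1)}$. So we may work on one interval $J$.

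Make a Whitney decomposition of $z\bar z$ in frequency as in \cite{TVV}, stopping at cubes of side $\ell_0$. We have $\|W\|_{L^{r'}(J\times\R^d)}\prec\mu^{a-\tau}$. By theorem \ref{tao}, the separated pairs contribute $\prec\mu^{a-\tau}\ell_0^{-a}\sim\mu^\tau$.

What remains is $O(\sum_\sigma|z_\sigma|^2)$, summed over the cubes $\sigma$ of side $\ell_0$. Pass to the frame moving with $\sigma$, and cut space into slabs of width $T^{1/2}\gtrsim\ell_0^{-1}$ in $x_1$. By (\ref{strip}), the integral of $W$ over $J$ times one slab is $\prec\mu^{2-d}T^{1/2}$. By Bernstein's inequality in $x$ and the Sobolev inequality in $t$, the suprema of $|z_\sigma|^2$ over these sets sum to $O(\ell_0^d(T\ell_0^2)^2\|z_\sigma\|_2^2)$. The total is $\prec\mu^{1-5\tau/2-(d+4)\tau'}\le\mu^{1/2}$. \bx

\section{Long-time Strichartz Estimates}
From now on $u\ne0$ is an $H^1$ solution of mass at most $M$, and $I$ is compact. For dyadic $\nu$ put $I_\nu=\{t\in I:\nu/2<N(t)\le\nu\}$. Let
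\[
s=1+\frac\theta6,\qquad\gamma=\frac\theta8,\qquad A_\la=\int_IN(t)^2\min\Big(1,\frac{N(t)}\la\Big)^sdt\le K_\la .
\]
Note that $A_\la$ decreases and $\la^sA_\la$ increases with $\la$.

\hd{The frequency center:} Fix a smooth $\varphi\ge0$, supported in $[-1,1]^d$ and positive on $[-\frac12,\frac12]^d$, with $\sum_{k\in\mathbf Z^d}\varphi(\cdot-k)=1$. For dyadic $\la$ put
\[
P_{\la,k}=\varphi(D/\la-k),\qquad\tP_{\la,k}=\sum_{|k'-k|_\infty\le1}P_{\la,k'},\qquad u_{\la,k}=P_{\la,k}u,\qquad u^*_{\la,k}=\omega_\la*|u_{\la,k}|.
\]
We omit $\la$ when $\la=1$. Let $x$ be a Lebesgue point of $u(t)$ with $u(t,x)\ne0$. As $\la\to\infty$, $u^*_{\la,k}(x)$ tends to $0$ if $k\ne0$, and to $|u(x)|\int\omega_1$ if $k=0$. So we can choose $k_\la$ measurably in $(t,x)$, equal to $0$ for large $\la$, such that
\[
k_\la\ \text{ maximizes }\ u^*_{\la,k}(x)\ \text{ among }\ |k-2k_{2\la}|_\infty\le40 .
\]
Define $\xi(t,x)=\lim_{\la\to0}\la k_\la$, and put $\xi=0$ at all other points. Then $|\xi(x)-\la k_\la|\lesssim\la$. When we make a Galilean transformation, we carry $\xi(t,x)$ and the lattices along with $u$.

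The distance from $u$ to a plane wave is measured by
\[
D_h(x)=|u(x+h)-e^{i\xi(x)\cdot h}u(x)|,\qquad\Omega(h)=\Omega(t,h)=\int(|u|+D_h)^{4/d}D_h^2\,dx .
\]
For another function $v$, define $\Omega[v]$ in the same way, with the same $\xi$. Put $h_j=2^jh$ and
\[
\Omega_j=\Omega(h)+\Omega(h_j)+\Omega(-h_j)+\Omega(h-h_j)+\mathop{\rm avg}_{|z|\le2|h_j|}\Omega(z).
\]
Let $t\in I_\nu$. If $\nu|h|\ge1$, put $\E(t,h)=\nu^2$. Otherwise let $n$ be the least integer with $2^{-n}\le(\nu|h|)^{3/4}$, and put
\begin{equation}\label{Edef}
\E(t,h)=\sum_{j=0}^n2^{-j}\Omega_j+4^{-n}\nu^2 .
\end{equation}
Thus $\Omega\lesssim\E\lesssim N(t)^2$. Finally put $\E_\la(t)=\int\omega_\la(h)\E(t,h)\,dh$ and $\Theta_\la=A_\la+\int_I\E_\la\,dt$.

\begin{theorem}\label{lts}
For all dyadic $\nu$ and all $h\ne0$,
\begin{equation}\label{lts1}
\int_{I_\nu}\E(t,h)\,dt\prec(\nu|h|)^\gamma(1+A_{1/|h|}),\qquad\int_I\E(t,h)\,dt\prec1+A_{1/|h|}.
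\end{equation}
Consequently, for $0<b\le\la$,
\begin{equation}\label{lts2}
\Theta_\la\prec1+A_\la,\qquad\Theta_\la\prec S_{>b}(I)+(b/\la)^\gamma(1+A_b).
\end{equation}
\end{theorem}

The proof takes up the rest of this section. We first bound the errors of frequency localization by $\Theta$. We then bound $\Theta$ by a small multiple of itself plus acceptable terms.

Let $m(D)f=\int\check m(h)f(\cdot+h)\,dh$ be a bump at scale $\la$. Put $\bar D=\int\omega_\la D_h\,dh$ and $F_h(x)=F(u(x+h))-e^{i\xi(x)\cdot h}F(u(x))$. Then
\begin{equation}\label{symb}
m(D)u=m(\xi(x))u+O(\bar D),\qquad m(D)F(u)=m(\xi(x))F(u)+\int\check m(h)F_h\,dh .
\end{equation}
Since $|F_h|\lesssim(|u|+D_h)^{4/d}D_h$, Jensen's inequality and (\ref{hol}) give
\begin{equation}\label{err}
\iint(|u|+\bar D)^{4/d}\bar D^2+\|(|u|+\bar D)^{4/d}\bar D\|_Y^2+\Big(\int\omega_\la\|F_h\|_Y\,dh\Big)^2\prec\Theta_\la .
\end{equation}

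\begin{lemma}\label{comm}
Let $v\in L^p$, $|a|\le1$, $|\nabla a|\le\sigma$, and $n\ge0$. Put
\[
\mathcal C(a,h)=\int a(x)\big(|v(x+h)|^{4/d}-|v(x)|^{4/d}\big)\bar v(x)v(x+h)\,dx .
\]
Then
\begin{multline*}
\Big|\mathcal C(a,h)+\frac2{d+2}\int\frac{a(x)-a(x-h_n)}{2^n}\,|v|^pe^{i\xi(x)\cdot h}dx\Big|\\
\lesssim\sum_{j=0}^n2^{-j}\Omega_j[v]+\big(4^{-n}+\sigma|h|\min(1,\sigma|h_n|)\big)\|v\|_p^p .
\end{multline*}
\end{lemma}
\pf Write $V=|v|^{4/d}$, $\Psi=\bar v\,v(\cdot+h)$, and $\delta_zf=f(\cdot+z)-f$. In this proof $D_z$ refers to $v$. Since $\delta_{2z}=2\delta_z+\delta_z^2$,
\[
\delta_hV=2^{-n}\delta_{h_n}V-\sum_{j<n}2^{-j-1}\delta_{h_j}^2V .
\]
Fix $j$, let $z=h_j$, and let $\mathbf D=D_h+D_z+D_{-z}+D_{h-z}$. Then $|\delta_zV|\lesssim(|v|+\mathbf D)^{4/d-1}\mathbf D$. Both $\Psi(x)$ and $\Psi(x-z)$ equal $|v(x)|^2e^{i\xi(x)\cdot h}+O((|v|+\mathbf D)\mathbf D)$. Therefore
\[
\Big|\int a\Psi\,\delta_z^2V\Big|=\Big|\int\delta_zV\,\delta_{-z}(a\Psi)\Big|\lesssim\Omega_j[v]+\min(1,\sigma|z|)^2\|v\|_p^p .
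\]
The sum of these terms over $j<n$, with weights $2^{-j}$, is acceptable.

Now let $y=h_n$ and take $j=n$ in $\mathbf D$. By Taylor's formula, $|v|^2\delta_yV=\frac2{d+2}\delta_y|v|^p+O((|v|+\mathbf D)^{4/d}\mathbf D^2)$. Hence
\[
\int a\Psi\,\delta_yV=\frac2{d+2}\int|v|^p\big(a(x-y)e^{i\xi(x-y)\cdot h}-a(x)e^{i\xi(x)\cdot h}\big)dx+O(\Omega_n[v]).
\]
It remains to replace $\xi(x-y)$ by $\xi(x)$. Where $|\xi(x)-\xi(x-y)|\le1/|y|$, this costs $2^{-n}|v|^p$. At the other points, average the inequality
\[
|v(x-y)|\,|e^{i\xi(x)\cdot z}-e^{i\xi(x-y)\cdot z}|\le D_z(x-y)+D_{z-y}(x)+D_{-y}(x)
\]
over $|z|\le|y|$. This bounds $|v(x-y)|$, and hence $|v(x)|$, by a constant times the average of the right side. So the integral of $|v|^p$ over these points is $O(\Omega_n[v])$. \bx

In particular, for $v=u$,
\begin{equation}\label{comm2}
|\mathcal C(a,h)|\lesssim\E(t,h)+\sigma|h|N(t)^2 .
\end{equation}
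Taking $a$ constant, we find that for a real bump $m$ at scale $\la$,
\begin{equation}\label{mass}
\Big|\frac d{dt}\jb{m(D)u,u}\Big|=2|\mathrm{Im}\jb{F(u),m(D)u}|\lesssim\E_\la(t).
\end{equation}

Fix a smooth $H$ with $H=0$ on $(-\infty,-1]$, $H=1$ on $[1,\infty)$, and $H'=\eta^2$, where $\eta$ is smooth and positive on $[-\frac12,\frac12]$.

\begin{lemma}\label{flux}
Let $f=Pu$, where $P$ is a bump at scale $1$ supported in $\xi_1\ge4$. Let $b(t)$ and $w(t)\ge1$ be Lipschitz on $[t_1,t_2]\subset I$, with $b'+|w'|\le5$. Put $a=H((x_1-b)/w)$. Then
\[
\int_{t_1}^{t_2}\!\!\int\partial_1a\,|f|^2\le\Big[\int a|f|^2dx\Big]_{t_1}^{t_2}+C\Theta_1+CM\int_{t_1}^{t_2}w^{-2}dt .
\]
\end{lemma}
\pf We have
\[
\frac d{dt}\int a|f|^2=\int a_t|f|^2+2\int\partial_1a\,\mathrm{Im}(\bar f\partial_1f)+2\,\mathrm{Im}\int a\bar fPF(u),
\]
and $a_t\ge-5\partial_1a$. Write $-i\partial_1f=m(D)f$ with $m=m(\xi_1)\ge3$ smooth and $m'$ supported in an interval of length $O(1)$. Commuting $m(D)$ with $\eta((x_1-b)/w)$ shows that the second term is at least $6\int\partial_1a|f|^2-CMw^{-2}$.

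The kernel of $P^*aP$ at $(x,x+h)$ is a function $a_h(x)$ with $|a_h|+w|\nabla a_h|\lesssim\omega_1(h)$. The third term has modulus $|\int\mathcal C(a_h,h)\,dh|$. By (\ref{comm2}) this is $O(\E_1+N^2/w)$. Finally, $N^2/w\le N^2\min(1,N)^s+w^{-2}$. \bx

\begin{corollary}\label{bil}
Let $\nu\le\la$ and $\Theta_\la\lesssim1$. Let $g=\rho*|Pu|$, where $P$ is a bump at scale $\la$ and $\rho$ is a positive measure of mass $O(1)$. Suppose $z$ has Fourier support in a cube of side $O(\la)$, separated from the support of $P$ by $6\la$ in some coordinate direction. Then
\[
\int_{I_\nu}\int g^{4/d}|z|^2\prec(\nu/\la)^\theta\|z\|_\V^2 ,
\]
and likewise for families.
\end{corollary}
\pf Rescale to $\la=1$. Then $|I_\nu|\lesssim\nu^{-2-s}A_1$. After a Galilean transformation and possibly a reflection, lemma \ref{flux} with constant $b$ and $w=2|J|^{1/2}$ gives (\ref{strip}) for $|Pu|$, and hence for $g$. Apply lemma \ref{gain}. \bx

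We next treat frequency cubes of small mass. Let $\la=1$ and $\mathcal G_k=\{(t,x):\xi(t,x)\in k+[-1,1]^d\}$. On $\mathcal G_k$ we have $\tP_ku=u+O(\bar D)$ by (\ref{symb}). Distinguishing the cases $|u|\le C\bar D$ and $|u|>C\bar D$, we get
\begin{equation}\label{pot}
\begin{gathered}
\varphi(\xi(x)-k)F(u)=W_ku_k+O(1_{\mathcal G_k}|u|^{4/d}\bar D),\\
0\le W_k\lesssim1_{\mathcal G_k}\min(|u|,|\tP_ku|)^{4/d}.
\end{gathered}
\end{equation}

\begin{lemma}\label{light}
There is $\epsilon_0(d)>0$ such that the following holds. Suppose $\Theta_\la\le1$, and $\sup_I\|\tP_{\la,k}u\|_2^2\le\epsilon\le\epsilon_0$ for all $k$ in a set $\mathcal L$. Then $\|(u_{\la,k})_{k\in\mathcal L}\|_\V\prec1$, $\|u_{\la,k}\|_X\prec1$ for $k\in\mathcal L$, and
\[
\iint_{\xi(t,x)\in\la(\mathcal L+[-\frac12,\frac12]^d)}|u|^p\prec(\epsilon+\Theta_\la)^{2/d}.
\]
\end{lemma}
\pf Let $\la=1$. The kernel of $P_k$ is $e^{-ik\cdot h}\check\varphi(h)$. Put
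\[
r_k=\int e^{-ik\cdot h}\check\varphi(h)\,\tP_k\mathcal RF_h\,dh,\qquad r^*=\int\omega_1(h)\,\big(\omega_1*|\mathcal RF_h|\big)\,dh .
\]
Then $|r_k|\lesssim r^*$. By (\ref{err}) and almost orthogonality in $L^2$, we have $\|r^*\|_X^2+\|(r_k)\|_\V^2\prec\Theta_1$. By (\ref{symb}) and (\ref{pot}), the function $g_k=u_k-r_k$ solves
\[
(i\partial_t+\Delta)g_k=\tP_k\big[W_kg_k+O\big(1_{\mathcal G_k}|u|^{4/d}(\bar D+r^*)\big)\big].
\]
We have $\|W_kg_k\|_Y\lesssim\epsilon_0^{2/d}\|g_k\|_X$, and $\|g_k\|_X$ is finite by Bernstein's inequality. So this term can be absorbed in (\ref{str}). The sets $\mathcal G_k$ have bounded overlap and $q'<2$, so the $Y$ norms of the other terms are square summable. Thus $\sum_{\mathcal L}(\|g_k\|_X^2+\|g_k\|_\V^2)\prec1$.

Where $\xi(x)\in k+[-\frac12,\frac12]^d$ we have $|u|\lesssim|g_k|+r^*+\bar D$. The last claim now follows from $\|g_k\|_{L^p_{t,x}}^p\le\|g_k\|_{L^\infty L^2}^{4/d}\|g_k\|_X^2$ and $\|g_k\|_{L^\infty L^2}^2\prec\epsilon+\Theta_1$. \bx

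Write $k\sim k'$ if $20\le|k-k'|_\infty\le80$. Put
\begin{gather*}
\Gamma(a,b)=\max(a,b)^{4/d}\min(a,b)^2=\min(a^{4/d}b^2,b^{4/d}a^2),\\
B_\nu(\la)=\sup_h\sum_{k\sim k'}\int_{I_\nu}\int\Gamma\big(u^*_{\la,k}(x),u^*_{\la,k'}(x+h)\big)\,dx\,dt .
\end{gather*}

\begin{lemma}\label{key}
If $\nu\le\la$, then $B_\nu(\la)\prec(\nu/\la)^\theta(1+\Theta_\la)$.
\end{lemma}
\pf Let $\la=1$, and fix a small $\epsilon=\epsilon(d)\le\epsilon_0/2$. After subdividing $I$ into $O(1+\Theta_1)$ intervals, we may assume $\Theta_1\ll\epsilon$. Call $k$ light if $\|\tP_ku\|_2^2\le\epsilon$ at the left endpoint of $I$, and heavy otherwise. By (\ref{mass}), lemma \ref{light} applies to the light indices. We have $(u_k^*)^2\lesssim\omega_1*|u_k|^2$, and corollary \ref{bil} is invariant under translation of $g$. So that corollary bounds the sum over all pairs with a light member by $\prec\nu^\theta$.

There are $O(M)$ heavy pairs. Fix one. Everything below is invariant under separate translations of the two pieces, so we may take $h=0$. By symmetry and a Galilean transformation, we may assume $k_1\ge10$, $k_1'\le-10$, and $|k|,|k'|\lesssim1$.

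\hd{Step 1: Monotone curves.} Let $m(t,b)=\int_{x_1>b}|\tP_ku|^2dx$ and $w_0=CM/\epsilon$. For $t'<t$, apply lemma \ref{flux} with a center moving at speed $4$ and with width $w_0+\mathrm{dist}(\cdot,\{t',t\})$. This gives
\[
m(t',b)\le m(t,b-2w_0+4(t-t'))+\epsilon .
\]
So $m^*(t,b)=\sup_{t'\le t}m(t',b-4(t-t'))$ satisfies $m(t,b)\le m^*(t,b)\le m(t,b-2w_0)+\epsilon$. For integers $1\le i\le M/\epsilon$ define
\[
\alpha_i(t)=\sup\{b:m^*(t,b)>i\epsilon\}\in[-\infty,\infty).
\]
Then $\alpha_i(t)-4t$ is nondecreasing. If $[b,b']$ contains no $\alpha_i(t)$, then $m^*(t,b)-m^*(t,b')\le\epsilon$. In that case $\tP_ku(t)$ has mass at most $2\epsilon$ in $b<x_1<b'-2w_0$. Reflecting in $x_1$, we get analogous curves $\beta_j(t)$ for $\tP_{k'}u$, with $\beta_j(t)+4t$ nonincreasing.

\hd{Step 2: Boxes.} Each set $\{t:|\alpha_i-\beta_j|\le20w_0\}$ is an interval of length $O(w_0)$. Since $\int\Gamma\,dx\lesssim N(t)^2$, these times contribute $\prec\nu^2$. The rest of $I$ consists of $\prec1$ intervals $J$ on which no difference $\alpha_i-\beta_j$ changes sign.

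Fix such a $J$. By monotonicity, for each $i,j$ there is a constant $b_{ij}$ that lies between $\alpha_i(t)$ and $\beta_j(t)$ throughout $J$, at distance at least $10w_0+4\,\mathrm{dist}(t,\partial J)$ from both. The points $b_{ij}$ cut $\R$ into $\prec1$ intervals $L$. For each $i,j$, the point $b_{ij}$ separates $L$ either from $\alpha_i$ or from $\beta_j$. Hence $L$ is separated in this way from every $\alpha_i$, or else from every $\beta_j$. By symmetry assume the former, and put $w(t)=w_0+\mathrm{dist}(t,\partial J)$. Then for $t\in J$, the function $\tP_ku(t)$ has mass at most $2\epsilon$ in the region $\mathrm{dist}(x_1,L)\le2w(t)$.

\hd{Step 3: The estimate in one box.} Let $\chi(t,x_1)$ be a cutoff at scale $w(t)$, supported in that region and equal to $1$ where $\mathrm{dist}(x_1,L)\le w(t)$. By (\ref{symb}), (\ref{err}) and (\ref{pot}), the function $z=\chi u_k$ solves
\[
(i\partial_t+\Delta)z=W_kz+G_1+G_2,\qquad\|G_1\|_Y\prec1,\qquad G_2=(i\chi_t+\partial_1^2\chi)u_k+2\partial_1\chi\,\partial_1u_k .
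\]
By step 2, $\|W_kz\|_Y\lesssim\epsilon^{2/d}\|z\|_X$. The source $G_2$ is supported within $2w(t)$ of $\partial L$. Lemma \ref{flux} with width $4w$, applied to $u_k$ and $\partial_1u_k$, gives $\|w^{1/2}G_2\|_{L^2_{t,x}}\prec1$. Commuting $\tP_k$ with the coefficients of $G_2$ gives $\|(1-\tP_k)G_2\|_{L^2_x}\lesssim M^{1/2}w^{-2}$, and $\int_Jw^{-2}\lesssim1$. So (\ref{str}) and lemma \ref{lateral} yield $\|z\|_X+\|z\|_\V\prec1$ on $J$.

For $x_1\in L$ we have $u_k^*\lesssim\omega_1*|\tP_kz|+w^{-1}\mathcal Hu$, where $\mathcal H$ is the Hardy--Littlewood maximal operator. Now use $\Gamma\le(u_{k'}^*)^{4/d}(u_k^*)^2$. The first term contributes $\prec\nu^\theta$ by corollary \ref{bil}. The second contributes $O(\nu^2\int_Jw^{-2})$. Summing over the boxes proves the lemma. \bx

\begin{lemma}\label{chain}
Let $O_\nu(r)=\sup_{|h|\le r}\int_{I_\nu}\Omega(t,h)\,dt$. Then, summing over dyadic $\la$,
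\[
O_\nu(r)^{1/2}\lesssim\sum_{\la>\nu}\min(1,\la r)B_\nu(\la)^{1/2}+\nu r\,(\nu^2|I_\nu|)^{1/2}.
\]
\end{lemma}
\pf Treating the set $|u(x+h)|>2|u(x)|$ from the point $x+h$, we get
\[
\Omega(h)\lesssim\sum_\pm\int|u|^{4/d}\min(|u|,D_{\pm h})^2dx .
\]
Fix $(t,x)$ with $U=|u(t,x)|>0$, such that $x$ and $x+h$ are Lebesgue points. Put
\[
m_\la(\zeta)=\prod_{\la'\ge\la}\ \sum_{|k-k_{\la'}|_\infty<20}\varphi(\zeta/\la'-k),\qquad z_\la=m_{2\la}(D)u,\qquad v_\la=(m_{2\la}-m_\la)(D)u .
\]
The $m_\la$ are bumps at scale $\la$, uniformly, and $u=z_{\la_1}+\sum_{\la>\la_1}v_\la$ at $x$ and $x+h$ for any dyadic $\la_1$. The function $z_\la$ is $m_{2\la}(D)$ applied to the sum of the $u_{\la,k}$ with $|k-2k_{2\la}|_\infty\le40$. The function $v_\la$ is obtained by keeping only those $k$ with $k\sim k_\la$. Each of these functions, and its image under $\la^{-1}(\nabla-i\xi(x))$, is bounded by a constant times the sum of the corresponding $u^*_{\la,k}$. Also, $u^*_{\la,k}$ is constant up to a bounded factor on balls of radius $1/\la$. Put
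\[
a_\la=u^*_{\la,k_\la}(x),\qquad\Gamma_\la=\sum_{k\sim k'}\sum_{y\in\{x,x+h\}}\Gamma(u^*_{\la,k}(x),u^*_{\la,k'}(y)).
\]
Let $\la_1$ be the largest dyadic number above $\nu$ with $a_{\la_1}<cU$, where $c$ is small. If there is none, let $\la_1=\nu$.

For $\la>\la_1$ we have $a_\la\ge cU$. By the maximality of $k_\la$, both $|v_\la(x)|$ and $\min(U,|v_\la(x+h)|)$ are then $O(U^{-2/d}\Gamma_\la^{1/2})$. So $v_\la$ contributes $O(\min(1,\la|h|)U^{-2/d}\Gamma_\la^{1/2})$ to $\min(U,D_h)$.

If $\la_1>\nu$, then $|z_{\la_1}(x)|\le U/2$, and so $U\lesssim\sum_{\la>\la_1}U^{-2/d}\Gamma_\la^{1/2}$. The contribution of $z_{\la_1}$ is $O(\min(1,\la_1|h|)U)$, which is bounded by the sum of the previous bounds. If $\la_1=\nu$, this contribution is $O(\nu|h|\mathcal Hu(x))$. In either case,
\[
U^{2/d}\min(U,D_h)\lesssim\sum_{\la>\nu}\min(1,\la|h|)\Gamma_\la^{1/2}+\nu|h|(\mathcal Hu)^{p/2}.
\]
Take the norm in $L^2(I_\nu\times\R^d)$. \bx

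\noindent\emph{Proof of theorem \ref{lts}:} Let $\mathcal Q=\sup_\la(1+\Theta_\la)/(1+A_\la)$. This is finite because $\Theta_\la\lesssim S(I)$. Recall that $A_\la\le\max(1,(\la r)^{-s})A_{1/r}$ and $s+\theta<2$. So lemmas \ref{key} and \ref{chain} give
\begin{equation}\label{osc}
O_\nu(r)\prec\mathcal Q\,(\nu r)^\theta(1+A_{1/r}).
\end{equation}
(This is trivial when $\nu r\ge1$.) For $\nu|h|<1$, insert (\ref{osc}) in (\ref{Edef}) to get
\[
\int_{I_\nu}\E(t,h)\,dt\prec\mathcal Q\Big(\sum_{j\le n}2^{j(s-1)}(\nu2^j|h|)^\theta+(\nu|h|)^{3/2-s}\Big)(1+A_{1/|h|}).
\]
The sum is dominated by the term $j=n$, which is $O((\nu|h|)^{\theta/4-\theta/8})$. So the right side is $\prec\mathcal Q(\nu|h|)^\gamma(1+A_{1/|h|})$.

Let $Z\ge1$. Use this bound when $\nu|h|<1/Z$, and use $\E\lesssim N(t)^2$ otherwise. We obtain
\[
\int_I\E(t,h)\,dt\prec(\mathcal QZ^{-\gamma}+Z^2)(1+A_{1/|h|}).
\]
Integrating against $\omega_\la$ gives $\mathcal Q\prec\mathcal QZ^{-\gamma}+Z^2$. Taking $Z$ to be a large power of $M$, we conclude that $\mathcal Q\prec1$. This proves (\ref{lts1}), whose first bound is trivial for $\nu|h|\ge1$. For (\ref{lts2}), integrate (\ref{lts1}) against $\omega_\la$, and use $\E\lesssim N(t)^2$ where $N(t)>b$. \bx

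\section{$\int N(t)^3dt$}
In this section we prove theorem \ref{mor}. We truncate the interaction Morawetz action in the relative frequency of the two particles, so that it is bounded and Galilean invariant.

Let $U=u(t,x)u(t,y)$, $z=x-y$, and $\Pi=D_x-D_y$. Define
\[
\mathcal B=\jb\Pi^{-1/2}\big(\nabla\jb z\cdot\Pi+\Pi\cdot\nabla\jb z\big)\jb\Pi^{-1/2},\qquad\mathcal M(t)=\jb{\mathcal BU,U}.
\]
By the symbol calculus $\mathcal B=b(z,\Pi)$, where
\[
b(z,\zeta)=2\nabla\jb z\cdot\nabla\jb\zeta+b_1,\qquad|\partial_z^\alpha\partial_\zeta^\beta b_1|\lesssim_{\alpha,\beta}\jb z^{-1-|\alpha|}\jb\zeta^{-1-|\beta|}.
\]
In particular $|\mathcal M|\lesssim M^2$. The function $\jb z$ is convex, and
\[
-\Delta^2\jb z=(d-1)(d-3)\jb z^{-3}+6(d-3)\jb z^{-5}+15\jb z^{-7}\ge0 .
\]
So $i[-\Delta_x-\Delta_y,\mathcal B]\ge0$. By the symmetry between $x$ and $y$,
\begin{equation}\label{Mder}
\mathcal M'(t)\ge\mathcal N(t):=2\jb{i[\,|u(x)|^{4/d},\mathcal B\,]U,U}.
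\end{equation}
The kernel of $b_1$ is dominated by a fixed integrable function. So Plancherel in $y$ and the Mikhlin theorem in $x$ give $\|\mathcal BU\|_{L^p_xL^2_y}\lesssim M^{1/2}\|u\|_p$. Hence
\begin{equation}\label{Ntriv}
|\mathcal N(t)|\prec N(t)^2 .
\end{equation}
Let $T(\zeta)$ be the positive square root of the Hessian of $\jb\zeta$. It is a symbol of order $-\frac12$, and $T(0)$ is the identity. Using the Hilbert--Schmidt norm, put
\[
\mathcal P(t)=\int|u(x)|^p\int\big|T(x-y)\,[T(\xi(x)-D)u](y)\big|^2dy\,dx,\qquad\varpi(h)=|h|^{-d}\jb h^{-100d}.
\]

\begin{lemma}\label{mainterm}
If $t\in I_\nu$ and $\nu\le1$, then
$|\mathcal N(t)-\frac8{d+2}\mathcal P(t)|\prec\int\varpi(h)\E(t,h)\,dh+\nu^{3+1/40}$.
\end{lemma}
\pf For $1\le\alpha\le\frac{11}{10}$, split at $|x-y|=1/\nu$ and use H\"older's inequality to get
\begin{equation}\label{newton}
\sup_x\int|x-y|^{-\alpha}|u(y)|^2dy\prec\nu^\alpha .
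\end{equation}
Write $b(z,\zeta)=\int\check b(z,h)e^{ih\cdot\zeta}dh$. For $h\ne0$ we have $|\partial_z^\alpha\check b|\lesssim\jb z^{-|\alpha|}\varpi(h)$. Then
\[
\mathcal N=-2i\int\mathcal C(a_h,h)\,dh,\qquad a_h(x)=\int\check b(x-y,h)\bar u(y)u(y-h)\,dy .
\]
The integral converges absolutely at $h=0$ because $u\in H^1$. By (\ref{newton}),
\[
|a_h|\prec\varpi(h),\qquad|\nabla a_h|\prec\varpi(h)\nu,\qquad|\nabla a_h(x)-\nabla a_h(x')|\prec\varpi(h)\nu(\nu|x-x'|)^{1/10}.
\]
For $\nu|h|<1$, apply lemma \ref{comm} with $n$ as in (\ref{Edef}), so that $\nu|h_n|\sim(\nu|h|)^{1/4}$. This gives
\[
\Big|\mathcal C(a_h,h)+\frac2{d+2}\int h\cdot\nabla a_h\,|u|^pe^{i\xi(x)\cdot h}dx\Big|\prec\varpi(h)\big(\E(t,h)+|h|\nu^3(\nu|h|)^{1/40}\big).
\]
The same bound is trivial for $\nu|h|\ge1$. Integrating in $h$, we see that up to acceptable errors $\mathcal N$ equals
\[
\frac4{d+2}\int|u(x)|^p\int\bar u(y)\,[(\nabla_z\cdot\nabla_\zeta b)(x-y,\xi(x)-D)u](y)\,dy\,dx .
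\]
Here $\nabla_z\cdot\nabla_\zeta b=2\,\mathrm{tr}(T(z)^2T(\zeta)^2)+\nabla_z\cdot\nabla_\zeta b_1$. In the first term, move one factor $T(\xi(x)-D)$ onto $\bar u$; this produces $\mathcal P$. The resulting commutator and the $b_1$ term have kernels bounded by $\jb{x-y}^{-2}$ times an integrable, rapidly decreasing function of the shift. By (\ref{newton}) they contribute $\prec\nu^{3+1/10}$. \bx

\begin{lemma}\label{lower}
If $1\le\Lambda\le Z$ and $Z$ is dyadic, then
\[
\int_{I\cap\{N\le1/Z\}}N^3dt\prec\Lambda^{d-1}\int_{I\cap\{N\le1/Z\}}\mathcal P\,dt+\Lambda^{-\gamma}(1+K_1).
\]
\end{lemma}
\pf Let $t\in I_\nu$ with $\nu\le1/Z$, and put $\ell=(\Lambda\nu)^{-1}\ge1$. In $\mathcal P$, restrict to $|x-y|\sim\ell$, where $|T(x-y)|^2\sim1/\ell$. The kernel $\check T$ is integrable and rapidly decreasing, and
\[
[T(\xi(x)-D)u](x+z)=e^{i\xi(x)\cdot z}u(x)\,\mathrm{Id}+O\Big(\int|\check T(h)|D_{z-h}(x)\,dh\Big).
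\]
So the inner integral in $\mathcal P$ is at least $\ell^{d-1}(c|u(x)|^2-C\int D_h(x)^2d\pi_\nu(h))$. Here $\pi_\nu$ is a probability measure, independent of $t$, with $\int|h|\,d\pi_\nu\lesssim\ell$.

The points where the second term exceeds half of the first carry $O(\int\Omega\,d\pi_\nu)$ of $\int|u|^p$. The points where $|u|^{4/d}\le N^2/(2M)$ carry at most $N^2/2$. At all other points the inner integral is $\gtrsim M^{-d/2}\Lambda^{1-d}\nu$. Hence
\[
N(t)^3\prec\Lambda^{d-1}\mathcal P(t)+\nu\int\Omega(t,h)\,d\pi_\nu(h).
\]
For every $h$ we have $\int_{I_\nu}\Omega(t,h)\,dt\prec(\nu|h|)^\gamma(1+A_\nu)$. This follows from (\ref{lts1}) if $\nu|h|\le1$, and it is trivial otherwise. So the last term contributes $\prec\Lambda^{-\gamma}\sum_{\nu\le1}\nu(1+A_\nu)$. Because $s>1$, we have $\sum_{\nu\le1}\nu A_\nu\lesssim K_1$. \bx

\noindent\emph{Proof of theorem \ref{mor}:} Integrate (\ref{Mder}). Use (\ref{Ntriv}) where $N(t)>1/Z$, and use lemma \ref{mainterm} with (\ref{lts1}) elsewhere. This gives
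\[
\int_{I\cap\{N\le1/Z\}}\mathcal P\,dt\prec1+S_{>1/Z}+Z^{-c}(1+K_1).
\]
By lemma \ref{lower},
\[
K_1\prec\Lambda^{d-1}(1+S_{>1/Z})+(\Lambda^{-\gamma}+\Lambda^{d-1}Z^{-c})(1+K_1).
\]
Choose $\Lambda$, and then $Z$, to be large powers of $M$. Then $K_{1/Z}\le ZK_1\prec1+S_{>1/Z}$. Rescaling gives the theorem for $H^1$ data, and approximation gives it in general. \bx

\section{$\int N(t)^2dt$}
We now show that $N(t)$ cannot reach a scale that is absent from the Fourier transform of $u$ at some fixed time. Let $\mu_t=|\hat u(t,\xi)|^2d\xi$, normalized so that its total mass is $\|u\|_2^2$.

\begin{theorem}\label{gap}
There are $\kappa=M^{-C_1}$ and $\delta=M^{-C_2}<\kappa$, with $C_1,C_2$ depending only on $d$, such that the following holds. Let $0<a\le b$ and $t_*\in I$. Suppose that $S_{>a}(I)\le\kappa$, $S_{>b}(I)\le\delta$, and
\[
(\mu_{t_*}\otimes\mu_{t_*})\{(\xi,\eta):\delta a\le|\xi-\eta|\le b/\delta\}\le\delta .
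\]
Then $S_{\ge a}(I)<\kappa$.
\end{theorem}

\noindent\emph{Proof of theorem \ref{main}, assuming theorem \ref{gap}:} If $S(I)>\kappa$, let $\la(I)>0$ be the least $\la$ with $S_{>\la}(I)\le\kappa$. Then $S_{\ge\la(I)}(I)\ge\kappa$.

Start from $I^0=I$. Given $I^j$ with $S(I^j)>1$, put $\la_j=\la(I^j)$. By theorem \ref{mor}, $S_{>\delta^3\la_j}(I^j)\le\delta^{-3}K_{\la_j}(I^j)\prec1$. So $I^j$ can be cut into at most $M^C$ intervals with $S_{>\delta^3\la_j}\le\delta$. Let $I^{j+1}$ be one of them on which $S$ is largest. Then $S(I^{j+1})\ge M^{-C}S(I^j)$. We continue as long as $S(I^{j+1})>1$, and in that case $\la_{j+1}\le\delta^3\la_j$.

Let $t_*$ lie in all of these intervals. Apply theorem \ref{gap} on $I^{j+1}$ with $a=\la_{j+1}$ and $b=\delta^3\la_j$. Its conclusion fails, so
\[
(\mu_{t_*}\otimes\mu_{t_*})\{\delta\la_{j+1}\le|\xi-\eta|\le\delta^2\la_j\}>\delta .
\]
These sets are disjoint, so there are at most $M^2/\delta$ of them. Therefore $S(I)\le M^{C(M^2/\delta+2)}\le\exp(M^{C'})$. \bx

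\noindent\emph{Proof of theorem \ref{gap}:} Normalize $a=1$ and $t_*=0$. We choose powers of $M$ in the following order: $\kappa$ small and $\la_0$ large (dyadic), then $\epsilon$ small, then $\delta$ small. Once a parameter is fixed, the constants in $\prec$ may depend on it. Let $R\sim b\delta^{-1/2}$ be dyadic. By theorem \ref{mor} and (\ref{lts2}),
\begin{equation}\label{apriori}
K_1\prec1,\qquad A_\la\prec\la^{-1}\ \ (\la\le1),\qquad\Theta_\la\prec\kappa+\la^{-\gamma}\ \ (\la\ge1),\qquad\Theta_R\prec\delta^c .
\end{equation}
In particular, we can make $\Theta_\la$ smaller than any given constant for all $\la\ge\la_0$.

\hd{Step 1: Reduction to one cluster.} Call $k$ light if $\|\tP_{R,k}u(0)\|_2^2\le\epsilon$. By (\ref{mass}) and lemma \ref{light}, the points with $\xi(t,x)$ in a light cube $R(k+[-\frac12,\frac12]^d)$ contribute $\prec\epsilon^{2/d}$ to $S(I)$. Fix $\epsilon$ so that this is at most $\kappa/8$.

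There are $O(M/\epsilon)$ other indices $k$. For each of them, averaging with respect to $\mu_0$ gives a point $\xi_k\in R(k+[-2,2]^d)$ with
\begin{equation}\label{ann}
\mu_0\{\delta\le|\xi-\xi_k|\le b/\delta\}\le\delta/\epsilon .
\end{equation}
Make a Galilean transformation so that $\xi_k=0$, and put $R'=100dR$ and $f=P_{\le R'}u$. We will find $v$ and $w$ with
\begin{equation}\label{claim}
f=v+w,\qquad\sup_IE(v(t))+\|w\|_X\prec\delta^c .
\end{equation}
Where $\xi(t,x)$ lies in the cube of index $k$, (\ref{symb}) gives $|u|\lesssim|v|+|w|+\bar D$, with $\bar D$ at scale $R$. Summing over $k$ and taking $\delta$ small, we get $N(t)^2\le\frac12+\rho(t)$ with $\rho\ge0$ and $\int_I\rho\le\kappa/4$. Then $S_{\ge1}(I)\le2\int_I\rho<\kappa$, as desired. It remains to prove (\ref{claim}).

\hd{Step 2: The equation for $f$.} Put $\la_1=100d\la_0$. The symbol of $(P_{\le R'}-P_{\le\la_0})^2$ is the difference of a bump at scale $R$ and a bump at scale $\la_0$. So (\ref{mass}) and (\ref{ann}) give
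\begin{equation}\label{annmass}
\sup_I\|f-P_{\le\la_0}u\|_2^2\lesssim\delta/\epsilon+\Theta_{\la_0}+\Theta_R .
\end{equation}
In the same way, lemma \ref{light} applies to the cubes of side $R$ that meet $\{R'\le|\xi|\le2R'\}$, with mass $\prec\delta^c$. It also applies to the cubes of side $\la_0$ that meet $\{\la_1/2\le|\xi|\le4\la_1\}$. Thus
\begin{equation}\label{shell}
\iint_{R'\le|\xi(t,x)|\le2R'}|u|^p\prec\delta^c,\qquad\iint_{\la_1/2\le|\xi(t,x)|\le4\la_1}|u|^p\prec1 .
\end{equation}
We have $(i\partial_t+\Delta)f=F(f)+G$, where $G=P_{\le R'}F(u)-F(f)$. If $m$ is the symbol of $P_{\le R'}$, then $m(\xi(x))F(u)-F(m(\xi(x))u)$ vanishes unless $R'\le|\xi(x)|\le2R'$. So (\ref{symb}), (\ref{err}) and (\ref{shell}) give $\|G\|_Y\prec\delta^c$.

\hd{Step 3: The high frequencies.} Let $w$ solve
\[
(i\partial_t+\Delta)w=P_{>\la_1}[F(f)-F(f-w)+G],\qquad w(0)=P_{>\la_1}f(0).
\]
This problem is locally solvable by the usual contraction argument. On an interval of existence, let $\mathsf y$ be $\|w(0)\|_2$ plus the $Y$ norm of the right side. Then $\|w\|_X+\|w\|_\V\lesssim\mathsf y$. With $g=|P_{\le\la_0}u|$,
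\[
|F(f)-F(f-w)|\lesssim\big(g^{4/d}+|f-P_{\le\la_0}u|^{4/d}+|w|^{4/d}\big)|w| .
\]
By (\ref{annmass}), the second term contributes at most $\mathsf y/4$. The third contributes $O(\mathsf y^{1+4/d})$. For the first we use (\ref{hol}) and estimate $\iint g^{4/d}|w|^2$.

The times with $N(t)>1$ contribute $O(\kappa^{2/(d+2)}\mathsf y^2)$ by H\"older's inequality. On $I_\nu$ with $\nu\le1$, split $w$ into pieces with $|\xi|\sim100d\la$ for dyadic $\la\ge\la_0$. Split each piece further into $O(1)$ cubes of side $\la$. Since $g\lesssim\omega_{\la_0}*|P_{\le2\la}u|$, corollary \ref{bil} applies to every piece. Summing in $\la$ and $\nu$,
\[
\|g^{4/d}w\|_Y^2\prec\big(\kappa^{2/(d+2)}+\la_0^{-\theta}\big)\mathsf y^2,
\]
with a constant independent of $\kappa$ and $\la_0$. We choose these two parameters so that this term also contributes at most $\mathsf y/4$. By continuity, $w$ exists on all of $I$, and
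\begin{equation}\label{wsmall}
\|w\|_X+\|F(f)-F(f-w)\|_Y\prec\delta^c .
\end{equation}

\hd{Step 4: The energy.} The function $v=f-w$ solves
\[
(i\partial_t+\Delta)v=F(v)+\Phi,\qquad\Phi=P_{\le\la_1}[F(u)-F(v)],\qquad v(0)=P_{\le\la_1}u(0).
\]
Since $\Phi=P_{\le\la_1}[F(f)-F(v)+G]$, we have $\|\Phi\|_Y\prec\delta^c$. By (\ref{ann}) and the Gagliardo--Nirenberg inequality, $E(v(0))\prec\delta^c$. Because $v\in L^p_{t,x}$ and $\Phi$ has bounded frequency, $v$ stays in $H^1$, and
\begin{equation}\label{dE}
\Big|\frac d{dt}E(v)\Big|\le|\jb{\Phi,F(v)}|+|\mathrm{Im}\jb{\Phi,\Delta v}| .
\end{equation}

For the first term it is enough to prove
\begin{equation}\label{PF}
\|P_{\le2\la_1}F(v)\|_{L^2_tL^q_x}\prec1 .
\end{equation}
By (\ref{wsmall}) and Bernstein's inequality, we may replace $v$ by $u$ here. Apply Bernstein's inequality from $L^2$ where $|u|\le1$, and from $L^{q'}$ elsewhere. The square of the norm is then
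\[
\prec\iint|u|^p\min(1,|u|^{4/d})\lesssim\sum_{\la\le1}\la^2\iint_{|u|^{4/d}\ge\la^2}|u|^p .
\]
Let $r=CM^{1/d}/\la$. If $|u(x)|^{4/d}\ge\la^2$, then the average of $|u|$ over the ball of radius $r$ about $x$ is at most $|u(x)|/2$. Hence $|u(x)|\le2\,\mathrm{avg}_{|h|\le r}D_h(x)$. By (\ref{lts1}) and (\ref{apriori}), the last integral is $\prec1+A_{1/r}\prec\la^{-1}$. This proves (\ref{PF}).

For the second term in (\ref{dE}), fix a dyadic $\nu_1\le1$. The set $\{N(t)>\nu_1\}$ has measure $\prec\nu_1^{-3}$, since $K_1\prec1$. By Bernstein's inequality it contributes $\prec\delta^c\nu_1^{-3/2}$. At the other times, put $m=\Delta P_{\le\la_1}$. Since $mv=mu-mw$,
\[
\mathrm{Im}\jb{\Phi,\Delta v}=\mathrm{Im}\jb{F(u),mu}-\mathrm{Im}\jb{F(u),mw}-\mathrm{Im}\jb{F(v),mv}.
\]
The first of these three terms contributes $\prec\nu_1^\gamma$, by (\ref{mass}) and (\ref{lts1}).

In the second, $mw$ has frequency in $\la_1\le|\xi|\le2\la_1$. By (\ref{symb}), (\ref{err}) and (\ref{shell}), a smooth projection of $F(u)$ to this shell has $Y$ norm $\prec1$. So this term contributes $\prec\delta^c$.

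For the third, apply lemma \ref{comm} to $v$, with $a$ constant and with $n$ as in (\ref{Edef}). When $\nu|h|\ge1$, use instead the trivial bound $\|v\|_p^p$. We have $\|v\|_p^p\lesssim N(t)^2+\|w\|_p^p$. Since $f$ is a convolution of $u$ with an $O(\omega_R)$ kernel, we also have
\[
\Omega[v](h)\prec\int\omega_R(z)\big(\Omega(h+z)+\Omega(z)\big)dz+\|w\|_q^2 .
\]
Now use $O_\nu(r+|z|)\le O_\nu(2r)+O_\nu(2|z|)$ and (\ref{osc}), where $\mathcal Q\prec1$. Summing over $j$ as in the proof of theorem \ref{lts}, and then over $\nu\le\nu_1$, shows that the third term contributes $\prec\nu_1^\gamma+\delta^c$.

Altogether, $\sup_IE(v)\prec\delta^c\nu_1^{-3/2}+\nu_1^\gamma$. Taking $\nu_1$ to be a small positive power of $\delta$ proves (\ref{claim}). \bx

\section{The radial case}
In this section we prove theorem \ref{radial}.

\hd{The lower bound:} Let $u_0=M^{1/2}\phi$, where $\phi$ is a fixed real, radial Schwartz function of unit mass. Then $E(u)\lesssim M^{1+2/d}$. By the virial identity,
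\[
\int|x|^2|u|^2dx=\int|x|^2|u_0|^2dx+8E(u)t^2\lesssim M\qquad\text{for }|t|\le M^{-1/d}.
\]
At these times half of the mass lies in a ball of radius $O(1)$, so $N(t)^2\gtrsim M^{1+2/d}$. Hence $\mathcal S_{rad}(M)\gtrsim M^{1+1/d}$.

\hd{The upper bound:} We avoid counting scales by finding a time at which the high frequencies are negligible in $L^p_{t,x}$. We use the radial Strichartz estimate of \cite{GW}: for radial $\phi$ and $\frac{4d-2}{2d-3}<r\le q$,
\[
\|e^{it\Delta}P_\la\phi\|_{L^2_tL^r_x}\lesssim\la^{d/2-1-d/r}\|\phi\|_2 .
\]
Take $r$ slightly below $q$. Suppose $\|g(t)\|_2\prec1$ and $\|g(t)\|_p^p\prec\nu^2$ for $t\in\mathcal T$. Then H\"older's inequality and interpolation give
\begin{equation}\label{rad}
\int_{\mathcal T}\int|g|^{4/d}|e^{it\Delta}P_{>\la}\phi|^2\prec(\nu/\la)^c\|\phi\|_2^2 .
\end{equation}
Let $u$ be radial, and let $L=S([t_-,t_+])$. We derive a contradiction if $L$ exceeds a large power of $M$.

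\hd{Step 1: A good time.} Let $v_\pm=e^{i(t-t_\pm)\Delta}u(t_\pm)$. By the Strichartz estimate and the pigeonhole principle, there is $I'\subset[t_-,t_+]$ with $S(I')\sim L^{9/10}$ and $\|v_\pm\|^p_{L^p(I'\times\R^d)}\prec L^{-1/10}$. Rescale so that $|I'|=S(I')/4$. Put
\[
\Xi(t)=\int_{t_-}^{t_+}|t-\tau|^{-2/p}\|F(u(\tau))\|_{p'}\,d\tau .
\]
By the Hardy--Littlewood--Sobolev inequality, $\|\Xi\|_{L^p(\R)}^p\lesssim L^{p-1}$. So there is $t_*\in I'$ with $\Xi(t_*)^p\lesssim L^{4/d+1/10}$. After reversing time if necessary, $I=I'\cap[t_*,\infty)$ has $S(I)\ge S(I')/2$. By Duhamel's formula and the dispersive estimate, for $t\ge t_*$,
\[
e^{i(t-t_*)\Delta}u(t_*)=v_-(t)+\psi(t),\qquad\|\psi(t)\|_2\le2M^{1/2},\qquad\|\psi(t)\|_p\lesssim\Xi(t_*),
\]
where $\psi$ is a radial free solution.

Let $\kappa$ be a small power of $M$, to be chosen, and define $\la(I)$ as in \S5. We have $S_{>1}(I)\ge S(I)-|I|\gtrsim L^{9/10}$. So theorem \ref{mor} gives $L^{9/10}\prec\la(I)$. Now rescale so that $\la(I)=1$. Then $K_1\prec1$, and the bounds on $A_\la$ and $\Theta_\la$ in (\ref{apriori}) hold. Since $\frac23+\frac1{20}-\frac9{10}<-\frac16$, we also have $\|\psi(t)\|_p^p\prec L^{-1/3}$ on $I$.

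For $L^{-1/12}\le\delta\le1$, put $z=P_{>\delta}e^{i(t-t_*)\Delta}u(t_*)$. Apply (\ref{rad}) with $g=P_{>\delta}\psi$. This gives $\|z\|_{L^p(I\times\R^d)}\prec L^{-c_0}$, with $c_0=c_0(d)\le\frac16$ independent of $\delta$. Take $\delta=L^{-c_0/2}$. Use (\ref{rad}) where $N(t)\le\delta^2$, and use H\"older's inequality with $S_{>\delta^2}(I)\prec\delta^{-2}$ elsewhere. We obtain
\[
\int_I\int|u|^{4/d}|z|^2\prec L^{-c}.
\]

\hd{Step 2: The energy.} Let $\la_1$ be a large power of $M$. Let $v=u-z-w$, where $w$ is the radial solution to
\[
(i\partial_t+\Delta)w=P_{>\la_1}[F(u)-F(u-z-w)],\qquad w(t_*)=0 .
\]
Put $\mathsf y=\|F(u)-F(v)\|_Y$. Apply (\ref{rad}) and lemma \ref{transfer} to each $P_\la w$ on each $I_\nu$ with $\nu\le1$; here $B\prec\la^2\nu^{-3}$. Where $N(t)>1$, use H\"older's inequality. This gives $\iint|u|^{4/d}|w|^2\prec(\kappa^c+\la_1^{-c})\mathsf y^2$. By (\ref{hol}),
\[
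\mathsf y^2\prec\iint\big(|u|^{4/d}|z+w|^2+|z+w|^p\big)\prec L^{-c}+(\kappa^c+\la_1^{-c})\mathsf y^2+\mathsf y^p .
\]
Fix $\kappa$ and $\la_1$ so that the middle term can be absorbed. By continuity, $w$ exists on $I$ and $\|w\|_X+\mathsf y\prec L^{-c}$.

As in \S5, $v$ satisfies (\ref{dE}) with $\Phi=P_{\le\la_1}[F(u)-F(v)]$, and (\ref{PF}) holds. Now $\|\Phi\|_Y\prec L^{-c}$, and $v(t_*)=P_{\le\delta}u(t_*)$ has energy $\prec\delta^2$.

By radial symmetry, a cube of side $c\la/M$ that meets $\{|\xi|\sim\la\}$ carries mass at most $\epsilon_0$ at every time. Cut $I$ into $\prec1+A_\la$ intervals on which $\Theta$ at that scale is at most $1$. Lemma \ref{light} then gives $\|P_\la u\|^2_{L^2_tL^q_x}\prec1+\la^{-1}$. Summing over $\la\lesssim\la_1$, and using $\|z\|_X+\|w\|_X\prec1$, we get $\|\Delta P_{\le2\la_1}v\|_{L^2_tL^q_x}\prec1$. So (\ref{dE}) yields $\sup_IE(v)\prec L^{-c}$.

Finally, $N(t)^2\lesssim E(v(t))+\|z(t)+w(t)\|_p^p$. If $L$ exceeds a large power of $M$, it follows that $S_{\ge1}(I)<\kappa$. This contradicts $\la(I)=1$ and proves theorem \ref{radial}. \bx

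\end{document}
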